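\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{convention}[thm]{Convention}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Err}{\mathcal E}

\begin{document}

\title{An asymptotic expansion of the metric entropy of the standard map}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f_k$ be the standard map, let $K=2\pi k$, and let $d$ be the distance from $K$ to $\pi\mathbb Z$. We prove that its entropy with respect to area satisfies, as $k\to\infty$,
\[
h_m(f_k)=\log\frac K2+\frac1{K^2}+\frac{\zeta(3/2,\{k\})}{2\pi^{3/2}K^{7/2}}+O_\varepsilon\bigl(K^{-4+\varepsilon}d^{-2}\bigr),
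\]
where $\zeta$ is the Hurwitz zeta function. This sharpens the recent estimate $h_m(f_k)=\log k+O(1)$ of Slijep\v cevi\'c. It confirms the correction $K^{-2}$ to Chirikov's formula predicted by Tomsovic and Lakshminarayan, and shows that the next term oscillates and is larger than they predicted. The only recent result that we use is the exponential scarcity of cancellations. New here are a quadratic recursion that reduces the entropy to a bounded time, and precise bounds on the interaction of visits to the critical circles.
\end{abstract}

\section{Introduction}

Consider the standard map
\[
f_k(x,y)=(x+y+k\sin2\pi x,\ y+k\sin2\pi x)
\]
on $\mathbb R^2/\mathbb Z^2$, with its invariant area $m$, its metric entropy $h_m(f_k)$ and its top Lyapunov exponent $\lambda_+$. Put
\[
K=2\pi k,\qquad d=\operatorname{dist}(K,\pi\mathbb Z),\qquad \zeta(s,a)=\sum_{j\ge0}(j+a)^{-s},
\]
and let $\{k\}$ be the fractional part of $k$. Theorem~\ref{thm:main} states that for every $\varepsilon>0$ and all large $k$ with $d>0$,
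\begin{equation}\label{eq:main}
\Bigl|h_m(f_k)-\log\frac K2-\frac1{K^2}-\frac{\zeta(3/2,\{k\})}{2\pi^{3/2}K^{7/2}}\Bigr|\le\frac{K^{\varepsilon}}{K^4d^2}.
\end{equation}
Thus $h_m(f_k)-\log(K/2)\sim K^{-2}$ outside the shrinking windows $d<K^{-1+\varepsilon}$. Inside them the difference is $O(K^{-2+\varepsilon})$. Moreover, for $d$ bounded below, the exponent $\lambda_+$ is at least $0.9\log K$ outside a set of area $O(K^{-4+\varepsilon})$ (Corollary~\ref{cor:main}).

The value $\log(K/2)$ goes back to Chirikov \cite{Ch}. Sinai \cite[p.~144]{Si} conjectured that the entropy is positive for all $k>0$ and tends to infinity. Knill \cite{Kn} conjectured a lower bound slightly below $\log(K/2)$, and noted that numerical experiments point to $\log(K/2)$ itself. Tomsovic and Lakshminarayan \cite{TL} observed an excess of order $K^{-2}$, and a heuristic computation with two consecutive times led them to the formula $\log(K/2)+1/(K^2-4)+O(K^{-6})$. Rigorous arguments have to allow for elliptic islands \cite{Du}. Shamis and Spencer \cite{SS} bounded the exponent of the associated Schr\"odinger operator outside a small set of energies; the resonances $K\in\pi\mathbb Z$ already appear in their study of a $3\times3$ determinant. Positivity of the entropy for all large $k$ was proved by OpenAI \cite{OA}. Slijep\v cevi\'c \cite{Sl} then showed that $0\le\log(K+4)-h_m(f_k)\le2^{430}$ for $k\ge\exp(2^{50000})$, and that the set of small exponents has area $O(1/\log k)$.

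The expansion \eqref{eq:main} proves the term $K^{-2}$ of \cite{TL}. Since $\zeta(3/2,\{k\})>2$, it also shows that the remainder $O(K^{-6})$ suggested there is incorrect for the entropy. From \cite{OA,Sl} we take the language of growth and Gromov products, and one theorem, quoted as Theorem~\ref{thm:can}. The idea of a quadratic inequality that comes from the approximate independence of past and future is due to \cite{Sl} and rests on the bridge estimate of \cite{OA}. We implement it differently, for the area of a set rather than for a mean loss of growth, and need no balance across scales. Unlike those of \cite{Sl}, our thresholds on $k$ are not explicit. In the windows $d<K^{-1+\varepsilon}$, where the accelerator islands occur, we do not decide whether $h_m(f_k)-\log(K/2)$ is positive, or whether it is $O(K^{-2})$.

\subsection{Structure of the argument}

Let $D_{a,b}$ be the determinant of the Jacobi matrix of the orbit on the times $a,\dots,b$. Telescoping gives
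\[
\EE\log|D_{1,n}/D_{2,n}|=\log(K/2)+J_2+\dots+J_n,
\]
where the \textbf{correction} $J_j$ involves $j$ consecutive times. We show that for a large fixed $n$ the left side equals the entropy up to the error in \eqref{eq:main}, that $J_4,\dots,J_n$ are within this error, and that $J_2$ and $J_3$ give the second and third terms.

The passage to a fixed $n$ rests on a recursion. Let $F_n$ be the set where growth is slow on some long interval $[0,b]$ with $b\le n$. Points that are slow both in the past and in the future have area $O(\PP(F_n)^2)$. Conversely, a slow interval contains a definite proportion of such points, unless it meets a long cancellation or a failure of growth at a bounded time. Hence
\[
\PP(F_{n+1})\le C\bigl(\epsilon+\PP(F_n)^2\bigr),
\]
where $\epsilon$ is essentially the probability of a failure at a bounded time, and so $\PP(F_n)=O(\epsilon)$ for all $n$.

At bounded times we use the distance $d$. Away from the resonances, every visit to a critical circle is adjacent to a strongly expanding step. The visits therefore form blocks of one or two, and consecutive blocks interact only with probability about $K^{-4}d^{-2}$. Two adjacent visits produce the term $K^{-2}$, and two visits at distance two produce the zeta function.

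\subsection{Structure of the paper}

Section~\ref{sec:set} fixes the notation and states the quoted results. Section~\ref{sec:rec} proves the recursion, and Section~\ref{sec:blocks} the estimates for blocks. Section~\ref{sec:high} bounds $J_n$ for $n\ge4$, Section~\ref{sec:low} computes $J_2$ and $J_3$, and Section~\ref{sec:end} proves the main results.

\vspace{1ex}\noindent\textbf{Statement on the use of AI.} This paper was written by an AI model.

\section{Transfer matrices and determinants}\label{sec:set}

This section defines the corrections and collects the tools used later.

\begin{convention}
The parameter $K$ is large, $M=K+4$, and $\PP$ and $\EE$ refer to $m$. Asymptotic notation refers to $K\to\infty$. Positive constants $c,C$ and the threshold on $K$ may depend on quantities declared fixed. A size is a power of two, and $t$ has size $V$ if $V\le|t|<2V$.
\end{convention}

The \textbf{position} $q_j\in\mathbb R/2\pi\mathbb Z$ is $2\pi$ times the first coordinate of $f_k^j(z)$. It satisfies
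\[
q_{j+1}+q_{j-1}=\phi(q_j),\qquad\phi(q)=2q+K\sin q.
\]
Each pair $(q_j,q_{j+1})$ is uniformly distributed and determines the orbit. The law of $(q_j)$ is therefore invariant under shifts and reflections of time. Put $v=\phi'=2+K\cos q$ and $v_j=v(q_j)$, so that $|v'|^2=K^2-(v-2)^2$. The zeros of $v$ are $\pm q_*$, where $q_*=\pi/2+O(1/K)$. On the arc about $\pm q_*$ where $|v|\le K/2$,
\begin{equation}\label{eq:fold}
\phi(q_*)\mp\phi(q)=\frac{v^2}{2K}\Bigl(1+O\Bigl(\frac{1+v^2}{K^2}\Bigr)\Bigr),\qquad\phi(q_*)=\pi+K+O(1/K).
\end{equation}

\begin{definition}
A \textbf{solution} is a sequence with $u_{j+1}+u_{j-1}=v_ju_j$. The \textbf{transfer matrix} $T_{a,b}\in\mathrm{SL}(2,\mathbb R)$ sends $(u_a,u_{a-1})$ to $(u_b,u_{b-1})$. The \textbf{growth} and the \textbf{Gromov product} are
\[
g(a,b)=\log_M\|T_{a,b}\|,\qquad(a|b)_i=\tfrac12\bigl(g(i,a)+g(i,b)-g(a,b)\bigr).
\]
Let $H_{a,b}$ be the tridiagonal matrix with diagonal $v_a,\dots,v_b$ and off-diagonal entries $-1$. Put $D_{a,b}=\det H_{a,b}$, with $D_{a,a-1}=1$ and $D_{a,a-2}=0$. For $n\ge2$ put
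\[
X_n=\frac1{D_{1,n-1}D_{2,n}},\qquad J_n=\EE\log|1-X_n|.
\]
\end{definition}

The function $g$ is a semimetric with $g(a,b)\le|a-b|$. The first row of $T_{1,n+1}$ is $(D_{1,n},-D_{2,n})$, and $D_{1,n}=\partial q_{n+1}/\partial q_1$ at fixed $q_0$. The Pl\"ucker identity for the Wronskians of four solutions gives
\begin{equation}\label{eq:pluck}
D_{a+1,b-1}D_{s,t}=D_{s,b-1}D_{a+1,t}-D_{s,a-1}D_{b+1,t}\qquad(s-1\le a<b\le t+1).
\end{equation}
In particular, since $\EE\log|v_1|=\log(K/2)$,
\begin{equation}\label{eq:tele}
1-X_n=\frac{D_{1,n}D_{2,n-1}}{D_{1,n-1}D_{2,n}},\qquad\EE\log\Bigl|\frac{D_{1,n}}{D_{2,n}}\Bigr|=\log\frac K2+\sum_{j=2}^nJ_j.
\end{equation}
If $s_l$ is a unit vector most contracted by $T_{0,l}$, then, as in \cite{BC},
\begin{equation}\label{eq:angle}
\|T_{0,l}\|\,|s_l\wedge s_{l+1}|\le\|T_{0,l}s_{l+1}\|\le M/\|T_{0,l+1}\|.
\end{equation}

Put $\delta=1/2400000$. An orbit has a \textbf{cancellation} of length $r$ at time $i$ if $g(i-r,i)$ and $g(i,i+r)$ are at least $(1-\delta)r$ and $g(i-r,i+r)\le\delta r$. The following theorem originates in \cite{OA}; this form is proved in the first appendix of \cite{Sl}.

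\begin{thm}[Scarcity of cancellations]\label{thm:can}
If $M\ge\exp(10^{12})$, then for all $i\in\mathbb Z$ and all integers $r\ge1$ a cancellation of length $r$ at time $i$ has probability at most $20000\,e^{-\delta r}$.
\end{thm}

We also use three classical facts.
\begin{itemize}
\item Pesin's formula \cite{Pe}: $h_m(f_k)=\EE\lambda_+$.
\item The sublevel estimate \cite{CCW}: if $p\ge1$ and $|u^{(p)}|\ge a$ on an interval, then the subset where $|u|\le t$ has length at most $C_p(t/a)^{1/p}$.
\item Khovanskii's theorem \cite{Kh}: for $n$ equations affine in the $q_j$ and $\sin q_j$, the number of nondegenerate solutions in $[-2\pi,2\pi]^n$ is bounded in terms of $n$.
\end{itemize}
The next lemma expresses the strong hyperbolicity of the hyperbolic plane \cite{NS}.

\begin{lemma}\label{lem:ptol}
For all integers $i,a,b,l$ we have $M^{-2(a|b)_i}\le M^{-2(a|l)_i}+M^{-2(l|b)_i}$.
\end{lemma}

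\begin{proof}
The norm $\|T_{a,b}\|$ is the largest Wronskian of two solutions that have unit vectors at the times $a$ and $b$ respectively. Apply the Pl\"ucker identity to maximizing pairs for $(a,b)$ and $(i,l)$. It gives $\|T_{a,b}\|\|T_{i,l}\|\le\|T_{a,l}\|\|T_{i,b}\|+\|T_{l,b}\|\|T_{i,a}\|$. Divide by $\|T_{i,a}\|\|T_{i,b}\|\|T_{i,l}\|$.
\end{proof}

\begin{lemma}\label{lem:crude}
For fixed $n$ and all $t>0$ we have $\PP(|D_{1,n}|\le t)\le K^Ct^c$. Consequently, if $Y$ is a fixed linear combination of functions $\log|D_{a,b}|$, then $\EE[\,|Y|;\,|Y|>\log^2K]\le K^{-10}$.
\end{lemma}

\begin{proof}
Let $\partial$ be the derivative in $q_1$ at fixed $q_0$. Since $\partial q_j=D_{1,j-1}$, each $\partial^iD_{1,n}$ is an integer polynomial $P_i$ in $K$ and the $\cos q_j,\sin q_j$ with $1\le j\le n$.

For large $K$ the $P_i$ have no common zero $(q_1,\dots,q_n)\in\mathbb C^n$. Indeed, given one, define entire functions of $w$ by $u_0=0$, $u_1=w$ and $u_{j+1}=\phi(q_j+u_j)-\phi(q_j)-u_{j-1}$. Then $u_{n+1}^{(i+1)}(0)=P_i=0$ for all $i$, so $u_{n+1}\equiv0$. Take a closed disc about $0$ on which the largest value of $|u_1|,\dots,|u_n|$ is $1$, attained by $u_j$. On this disc $u_j$ takes values of moduli $1/2$ and $1$. For one such value $u$, the point $q_j+u/2$ is at distance at least $1/8$ from the zeros of the cosine. Hence $|\sin(q_j+u)-\sin q_j|=2|\cos(q_j+u/2)\sin(u/2)|\ge c$, whereas the recurrence bounds this quantity by $4/K$.

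Apply the Nullstellensatz at one large transcendental $K$. It expresses $1$ through $P_0,\dots,P_p$ and the relations $\cos^2q_j+\sin^2q_j=1$, with coefficients that are polynomials over $\mathbb Q(K)$. This identity holds for all large $K$. So $\max_{i\le p}|\partial^iD_{1,n}|\ge K^{-C}$ on the torus, while the derivatives of order at most $p+1$ are at most $K^C$. Cut each circle $q_0=\mathrm{const}$ into $K^{O(1)}$ arcs, on each of which one of these derivatives stays above $K^{-C}/2$ in modulus, and apply the sublevel estimate. The second assertion follows, since $|D_{1,n}|\le M^n$.
\end{proof}

\section{From a bounded time to all times}\label{sec:rec}

This section shows that the probability of slow growth at any large time is controlled by the probability of slow growth at one bounded time (Proposition~\ref{prop:rec}). Put $\beta=\delta/10$, $\gamma=\beta^3$ and $\theta=\gamma^5$, and let $n_0\ge\log^2K$ be an integer. The constants in the two lemmas below are absolute.

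\begin{definition}
The \textbf{deficit} of $[a,b]$ is $\operatorname{def}(a,b)=b-a-g(a,b)$; it is nonnegative and superadditive. The interval is \textbf{$\alpha$-slow} if its deficit exceeds $\alpha(b-a)$. Let $\tau^+$ and $\tau^-$ be the least $l\ge1$ for which $[0,l]$, respectively $[-l,0]$, is $\beta$-slow. Put
\[
E_n^\pm=\{n_0<\tau^\pm\le n\},\qquad F_n=\{[0,b]\text{ is $\tfrac\beta2$-slow for some }n_0<b\le n\}.
\]
\end{definition}

\begin{lemma}\label{lem:prod}
For all $n\ge n_0$ we have $\PP(E_n^+\cap E_n^-)\le C\,\PP(F_n)^2$.
\end{lemma}

\begin{proof}
We cover the two sets by transverse families of weighted Bowen balls. Let $z\in E_n^+$ and $b=\tau^+(z)$, so that $\|T_{0,l}\|\ge M^{0.99l}$ for $0\le l\le b$.

\textbf{A decaying solution.} Here we use only $|v_p|\le K+2$ and $\|T_{0,l}\|\ge M^{0.98l}$. By \eqref{eq:angle}, $|s_l\wedge s_b|\le2M^{0.02-1.96l}$, so $\|T_{0,l}s_b\|\le3M^{-0.94l}$ for $1\le l\le b$. Hence there is a solution $U$ with
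\[
U_{-1}=1,\qquad|U_p|\le4M^{-0.9(p+1)}\quad(0\le p\le b).
\]
Let $t$ be the solution with $t_{-1}=0$ and $t_0=1$. The initial vectors of $t$ and $U$ are almost orthonormal, so $\|T_{0,l}\|\sim\|(t_l,t_{l-1})\|$ for $1\le l\le b$.

\textbf{Perturbation.} Let $|\tilde v_p|\le K+2$ and $|\tilde v_p-v_p|\le M^{1-(p+1)/4}$ for $0\le p<b$, and mark the objects built from $\tilde v$ with a tilde. Variation of constants and $|t_l|,|\tilde t_l|\le M^l$ give, for $p\le b$,
\[
\tilde t_p=t_p+\sum_{0\le l<p}(t_pU_l-U_pt_l)(\tilde v_l-v_l)\tilde t_l=(1+o(1))t_p+O(M^{0.85p-1}).
\]
Thus the previous paragraph applies to $\tilde v$, and $\|\tilde T_{0,b}\|\sim\|T_{0,b}\|$. Let
\[
w=w(z)=\min_{0\le p\le b}M^{-(p+1)/4}/|t_p|
\]
be attained at $p=j$. Then $w\le CM^{-1.24b}$ and $|t_j|\ge M^{0.98b}$. It follows that $\tilde t_j\sim t_j$ and $w|\tilde t_p|\le(1+o(1))M^{-(p+1)/4}$. Every solution $\xi$ for $\tilde v$ has the form
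\begin{equation}\label{eq:xi}
\xi_p=\xi_{-1}\tilde U_p+\xi_*\tilde t_p,\qquad\text{and in particular}\qquad\xi_j=\tilde t_j\bigl(\xi_0+o(1)\xi_{-1}\bigr).
\end{equation}

\textbf{Balls.} Let $\varrho_b(z,z')$ be the minimum of $\max_{-1\le p\le b}M^{(p+1)/4}|q_p-q_p'|$ over real lifts of the two orbits that satisfy the recurrence in $\mathbb R$. These are metrics, increasing in $b$. Let $\mathcal B(z,r)$ be the closed ball of radius $r$ for $\varrho_{\tau^+(z)}$. By the mean value theorem, \eqref{eq:xi} applies to the difference of any two orbits in $\mathcal B(z,1)$, and to tangent vectors there. The comparison of norms gives $\mathcal B(z,1)\subset F_n$.

The map $(q_{-1},q_j)$ has Jacobian $\sim|t_j|$ on $\mathcal B(z,\frac12)$. Suppose that the difference $\xi$ between an orbit in this ball and that of $z$ has $|\xi_{-1}|\le1/8$ and $|\xi_j|\le w|t_j|/8$. Then $|\xi_*|\le w/4$, and by \eqref{eq:xi} the point is interior to the ball. So the image of the boundary misses this rectangle, and the image of the ball covers it. Hence $\PP(\mathcal B(z,\frac12))\ge cw$.

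The reflection $q_p\mapsto q_{-1-p}$ gives objects $\mathcal B',w',t',j'$ for each $z'\in E_n^-$. On $\mathcal B(z,1)\cap\mathcal B'(z',1)$ the map $(q_j,q_{-1-j'})$ is injective and has Jacobian $\sim|t_jt'_{j'}|$, by \eqref{eq:xi} and its reflection. Its image lies in a rectangle with sides $2w|t_j|$ and $2w'|t'_{j'}|$. So this intersection has area at most $Cww'$.

\textbf{Covering.} Select disjoint balls $\mathcal B(z_i,\frac12)$ with $z_i\in E_n^+$ greedily, in order of increasing $\tau^+$. Since the metrics increase, the balls $\mathcal B(z_i,1)$ cover $E_n^+$, and $\sum_iw(z_i)\le C\,\PP(F_n)$. Do the same for $E_n^-$, and sum over all pairs of balls.
\end{proof}

\begin{lemma}\label{lem:dens}
Let $\epsilon_0=\PP([0,8n_0]\text{ is $\gamma^4$-slow})$. For all $n\ge n_0$,
\[
\PP(F_{n+1})\le C\bigl(\epsilon_0+K^{-10}+\PP(E_n^+\cap E_n^-)\bigr).
\]
\end{lemma}

\begin{proof}
Call a time $i$
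\begin{itemize}
\item \emph{rough} if it is an endpoint of a $\gamma$-slow interval of length at most $2n_0$;
\item \emph{spoiled} if $[i-4n_0,i+4n_0]$ is $\gamma^4$-slow;
\item \emph{trapped} if $f_k^i(z)\in E_n^+\cap E_n^-$;
\item \emph{shadowed} if, for some $r\ge\beta n_0/5$, a cancellation of length $r$ occurs at a time within $5r/\beta$ of $i$.
\end{itemize}
By Theorem~\ref{thm:can} a given time is shadowed with probability at most $K^{-10}$. Let $[0,b]$ be $\frac\beta2$-slow, with $n_0<b\le n+1$. We show that at least $\gamma^2b/4$ of its times are spoiled, trapped or shadowed. The lemma then follows from the maximal ergodic inequality.

Let $\mathcal P^-$ be the set of $i\in[0,b]$ for which no $[s,i]\subset[0,b]$ is $\beta$-slow, and define $\mathcal P^+$ likewise with intervals $[i,s]$. A time in $(0,b)$ that is neither rough nor trapped lies in $\mathcal P^-\cup\mathcal P^+$. For $i\in\mathcal P^-$ and $1\le l<i$ we have $2(i-l|i-l-1)_i\ge2(1-\beta)l-\beta$. Summing with Lemma~\ref{lem:ptol},
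\begin{equation}\label{eq:back}
(s|i-r)_i\ge(1-2\beta)r\qquad(r\ge1,\ 0\le s\le i-r).
\end{equation}

\textbf{Short steps.} Let $i\in\mathcal P^-$, and let $t=i+\ell\le b$ be a time that is not rough, with $1\le\ell\le n_0$. For $i-\ell\le s\le i$ we have $2(s|t)_i\le\operatorname{def}(s,t)\le2\gamma\ell$. For $0\le s<i-\ell$, Lemma~\ref{lem:ptol} and \eqref{eq:back} give $M^{-2(s|t)_i}\ge M^{-2\gamma\ell}-M^{-\ell}\ge M^{-3\gamma\ell}$. Thus $g(s,t)\ge g(s,i)+(1-4\gamma)\ell$ for $0\le s\le i$, and $t\in\mathcal P^-$. The case $\ell=1$ gives, for $0\le s<s'\le b$,
\begin{equation}\label{eq:def}
\operatorname{def}(s,s')\le4\gamma(s'-s)+2\,\#\{s\le i<s':\ i\notin\mathcal P^-\text{ or $i+1$ is rough}\}.
\end{equation}
The reflected inequality holds for $\mathcal P^+$.

\textbf{Runs.} Let $i+1,\dots,i+\ell$ be a maximal run of times in $(0,b)\setminus\mathcal P^-$, so that $i\in\mathcal P^-$. We claim that at least $\gamma\ell$ of them are rough, trapped or shadowed. If $\ell\le n_0$, all are rough by the previous step. Let $\ell>n_0$, and suppose that fewer than $\gamma\ell$ are rough or trapped. The others lie in $\mathcal P^+$, so the reflection of \eqref{eq:def} gives $\operatorname{def}(i,i+\ell)\le9\gamma\ell$.

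Let $t\in[i,i+\ell]$ maximize $g(i,t)-(1-\beta)(t-i)$; the maximum is at least $\beta\ell/2$. By the triangle inequality no $[s,t]$ with $s\ge i$ is $\beta$-slow. Since $t\notin\mathcal P^-$, some $[s,t]$ with $0\le s<i$ is $\beta$-slow, and then $(s|t)_i\ge r:=\lfloor\beta\ell/4\rfloor$. In particular $s\le i-r$ and $t\ge i+r$. Both $g(i,i+r)$ and $(t|i+r)_i$ are at least $r-9\gamma\ell\ge(1-\beta)r$. With \eqref{eq:back} and Lemma~\ref{lem:ptol} we get $M^{-2(i-r|i+r)_i}\le3M^{-2(1-2\beta)r}$, whence $g(i-r,i+r)\le4\beta r+1\le\delta r$. This is a cancellation of length $r$ at $i$, and it shadows the whole run.

\textbf{Counting.} Suppose that $Z$ times of $[0,b]$ are rough, trapped or shadowed. By the claim and \eqref{eq:def}, $\beta b/2\le4\gamma b+2Z/\gamma+2Z$, so $Z\ge\gamma^2b$.

Consider $n_0$ consecutive times, one of which is not spoiled. The slow intervals attached to its rough times have a subcover made of two nonoverlapping families. By superadditivity each family has total length at most $8\gamma^3n_0$, so at most $32\gamma^3n_0$ of these times are rough. Cover $[0,b]$ by at most $2b/n_0$ such segments inside it, with overlap at most two. The number of rough times is then at most $64\gamma^3b$ plus twice the number of spoiled times. This proves the required count.
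\end{proof}

\begin{prop}\label{prop:rec}
Fix $N\ge1$, and let $\epsilon=\PP([0,2N]\text{ is $\theta$-slow})$. Then
\[
\PP\bigl(g(0,l)<0.9\,l\text{ for some }l\ge30N\bigr)\le C(\epsilon\log^2K+K^{-10}).
\]
\end{prop}

\begin{proof}
Take $n_0=N\lceil\log^2K\rceil$. Outside a set of area $C\epsilon\log^2K$, no interval $[i-N,i+N]\subset[0,8n_0]$ with $i\in N\mathbb Z$ is $\theta$-slow. We then argue as in the avalanche principle \cite{GS}. Suppose that $(0|i-N)_i\ge N/2$, which holds for $i=N$. Lemma~\ref{lem:ptol} gives $M^{-2(0|i+N)_i}\ge M^{-2\theta N}-M^{-N}\ge M^{-3\theta N}$. Hence $g(0,i+N)\ge g(0,i)+(1-5\theta)N$ and $(0|i)_{i+N}\ge N/2$. By induction $g(0,i)\ge(1-5\theta)i$ for the multiples $i\le8n_0$ of $N$. So $g(0,l)\ge0.9\,l$ for $30N\le l\le n_0$ outside this set, and $\epsilon_0\le C\epsilon\log^2K$.

Put $\epsilon_1=\epsilon_0+K^{-10}$. The two lemmas give $\PP(F_{n+1})\le C_1(\epsilon_1+\PP(F_n)^2)$, and $F_{n_0}$ is empty. If $4C_1^2\epsilon_1\le1$, induction gives $\PP(F_n)\le2C_1\epsilon_1$ for all $n$, which treats $l>n_0$. Otherwise the proposition is trivial.
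\end{proof}

\section{Links and blocks}\label{sec:blocks}

This section bounds the interaction of critical visits (Proposition~\ref{prop:two}) and deduces the input of Proposition~\ref{prop:rec}. All intervals of time here, called \textbf{windows}, have fixed length.

\begin{convention}
Fix $0<\eta<1/100$ and put $\Lambda=K^\eta$. Put $\rho=Kd$ if $Kd\ge\Lambda^{10}$, and $\rho=1$ otherwise; thus $\rho\le\pi K/2$. Put
\[
\mu=\tfrac12\sqrt\rho,\qquad\Err=(K\rho)^{-2}.
\]
We write $A\lesssim B$ if $A\le C\Lambda^pB$ with an absolute exponent $p$. The constant $C$ may depend on $\eta$ and on the windows, and fixed powers of $\log K$ are absorbed. A time $j$ is \textbf{low} if $|v_j|\le\Lambda$. When $\rho>1$, it is \textbf{high} if $|v_j|\ge\mu^2=\rho/4$.
\end{convention}

\begin{lemma}\label{lem:nonres}
Let $\rho>1$. If $|v_j|\le\mu$, then $j-1$ or $j+1$ is high.
\end{lemma}

\begin{proof}
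Otherwise each of $q_{j\pm1}$ is within $1.1(\rho/4+2)/K$ of $\pi/2+\pi\mathbb Z$. So $\phi(q_j)$ is within $0.55d+O(1/K)$ of $\pi\mathbb Z$. By \eqref{eq:fold} it is also within $d/4+O(1/K)$ of $\pm(\pi+K)$. Hence $d\le0.8d+O(1/K)$, which contradicts $Kd\ge\Lambda^{10}$.
\end{proof}

\subsection{Branches of a link}\label{sub:links}

Everything in this subsection holds with any threshold between $K^\eta$ and $\sqrt K$ in place of $\Lambda$.

For $a<b$, the possibly empty set $(a,b)$ of times strictly between $a$ and $b$ is a \textbf{link} if none of them is low. Its determinant is $L=D_{a+1,b-1}\sim\prod_{a<j<b}v_j$. Fix lifts to $[-2\pi,2\pi]$ of the two arcs of $\{|v|\le\Lambda\}$ and of the two arcs of $\{v\ne0\}$. Lift low positions by the former and other positions by the latter. The \textbf{symbol} at time $j$ is the integer $(\phi(q_j)-q_{j-1}-q_{j+1})/2\pi$.

Let $q_a$ and $q_b$ range over given lifted arcs of length at most $3\Lambda/K$, so that $(x,x')=(Kq_a,Kq_b)$ ranges over a rectangle $Q$. As long as $|v_j|\ge\Lambda/2$, the maximum principle shows that the positions on the link are determined by $(x,x')$, the symbols and the signs of the $v_j$. Moreover
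\begin{equation}\label{eq:der}
K\,dq_j=L^{-1}\bigl(D_{j+1,b-1}\,dx+D_{a+1,j-1}\,dx'\bigr).
\end{equation}
Both coefficients are $O(1/\Lambda)$ on the link. So each such piece of orbit continues smoothly over all of $Q$, and its values $v_j$ vary by $O(1)$. We call this family a \textbf{branch}. On a branch,
\begin{equation}\label{eq:area}
dm=\frac{dx\,dx'}{4\pi^2K^2|L|}.
\end{equation}
The \textbf{weight} of a set of branches is $\sum\max_Q|L|^{-1}$. If $v_j$ has size $V_j$, its symbol has $O(1+V_j^2/K)$ possible values, by \eqref{eq:fold}. So the branches with given sizes have weight at most
\begin{equation}\label{eq:weight}
C\prod_{a<j<b}\bigl(1/V_j+V_j/K\bigr).
\end{equation}
The total weight is $O(1)$. For a link consisting of one time of size $V\ge c\mu$, the weight is $O(V/\rho)$.

Let $a$ be a low time of a window. If $(a,b)$ is the longest link inside the window to the right of $a$, put $r_a^+=D_{a+2,b-1}/D_{a+1,b-1}$. Define $r_a^-$ symmetrically, and put
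\[
y_a=v_a-r_a^--r_a^+.
\]
We write $\Delta$ for the difference between two orbits. Distances of positions are taken on the circle.

\begin{lemma}\label{lem:lip}
Consider two orbits for which $a$ is low, with $r_a^\pm$ computed on the same intervals, on which $|v_j|\ge\Lambda/2$. Then
\[
|\Delta r_a^+|+|\Delta r_a^-|\le CK\Lambda^{-1}\max(|\Delta q_a|,|\Delta q_{a+1}|).
\]
The same holds with $a-1$ in place of $a+1$.
\end{lemma}

\begin{proof}
Let $w_j$ be the maximum of $\Lambda$ and the two values of $|v_j|$, and let $e_j=\max(|\Delta q_j|,|\Delta q_{j-1}|)$. Then $e_{j+1}\le Cw_je_j$: this is trivial if $|\Delta q_j|\ge1$, and follows from the mean value theorem otherwise. Put $r_b=0$ and $r_j=1/(v_j-r_{j+1})$ for $a<j<b$, so that $r_a^+=r_{a+1}$. We have
\[
|\Delta r_j|\le C(Ke_j+|\Delta r_{j+1}|)/(\Lambda w_j),
\]
and backward induction gives $|\Delta r_a^+|\le CK\Lambda^{-2}e_{a+1}$. Symmetrically $|\Delta r_a^-|\le CK\Lambda^{-2}e_a$. Finally, $e_a$ and $e_{a+1}$ differ by a factor at most $C\Lambda$.
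\end{proof}

Once the low times of the window are fixed, the lemma and \eqref{eq:der} give, on a branch of $(a,b)$,
\begin{equation}\label{eq:y}
\Delta y_a=\pm(1+o(1))\Delta x+o(1)\,\Delta x'/|L|.
\end{equation}
A function $\omega$ on a subset of $Q$ is \textbf{steep in $x$} if $|\Delta\omega|\ge|\Delta x|/2$ whenever $|\Delta x|\ge|\Delta x'|$. Thus $y_a$ is steep in $x$, and $y_b$ is steep in $x'$ if $b$ is low. If $\omega$ is steep in $x$ and $\omega'$ is steep in $x'$, then $(\omega,\omega')$ has a Lipschitz inverse, so preimages have area at most a constant times that of the image. If also $|\omega|,|\omega'|\le M$, then
\begin{equation}\label{eq:hyp}
\operatorname{area}\{|\omega\omega'-\alpha|\le s\}\le Cs\log K\qquad(\alpha\in\mathbb R,\ s\ge K^{-10}).
\end{equation}
For a link of one time of size $V\ge c\mu$, the number $L^{-2}$ varies by $O(V^{-3})$ on a branch. Hence
\begin{multline}\label{eq:split}
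\PP\bigl(a,a+2\text{ low},\ v_{a+1}\text{ not low and of size }V,\ |y_ay_{a+2}-v_{a+1}^{-2}|\le s\bigr)\\
\le CK^{-2}\frac V\rho\,(s+V^{-3})\log K.
\end{multline}

\subsection{One block and two blocks}

\begin{definition}
A link is \textbf{weak} if $\prod|v_j|>\rho/8$, the empty product being $1$. The weak links divide the low times of a window into \textbf{blocks}. Let $S$ be the Schur complement of the Jacobi matrix of the window on its low times. It is tridiagonal, with diagonal entries $y_a$ and an off-diagonal entry $-1/L$ for each link between consecutive low times. For a block $B$, let $S_B$ be its principal submatrix, and let $\sigma_B$ be the least modulus of an eigenvalue of $S_B$.
\end{definition}

If $\rho=1$, every link is weak and every block is a \textbf{single} time. Let $\rho>1$, and consider a link between two low times that is not weak. It contains no high time. By Lemma~\ref{lem:nonres} all its times have $|v_j|>\mu$, so there is at most one. By the same lemma the two outer neighbours of its ends are high. A block is therefore a single, a \textbf{close pair} of adjacent times, or a \textbf{split pair} whose middle time has $\mu<|v_j|\le\rho/8$. The size $V$ of a split pair is that of this $v_j$.

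\begin{lemma}\label{lem:one}
In a fixed window the following hold.
\begin{enumerate}
\item[(a)] For $t\ge1$, some pair has $\sigma_B\le t\rho^{-2}$ with probability $\lesssim t\Err$.
\item[(b)] Some split pair has $|\det S_B|\le1/(\rho V)$ with probability $\lesssim\Err$.
\item[(c)] Some block has $\sigma_B\le K^{-3}$ with probability $\lesssim\Err$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a pair, $|\det S_B|\le C\Lambda\sigma_B$. So (a) and (b) follow from \eqref{eq:area} and \eqref{eq:hyp} for close pairs, and from \eqref{eq:split} for split pairs. For a single $\{a\}$, fix the low times, the low arc and $q_{a+1}$. Lemma~\ref{lem:lip} gives $|\Delta y_a|\ge K|\Delta q_a|/2$, so $\PP(|y_a|\le K^{-3})\le CK^{-4}$. With (a) this proves (c).
\end{proof}

\begin{prop}\label{prop:two}
For $t\ge1$, the probability that a fixed window has consecutive blocks with $\sigma_B\sigma_{B'}\le t\rho^{-2}$ is $\lesssim t\Err$.
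\end{prop}

\begin{proof}
Discard the event of Lemma~\ref{lem:one}(b). Fix the low times, the arcs containing the low positions, and the places, types and sizes of $B$ and $B'$; there are $\lesssim1$ choices. Let $(a,b)$ be the link between $B$ and $B'$, so that $|L|\ge c\rho$. By \eqref{eq:area} we must bound the weight of the branches that occur, and an area on each branch. For two singles \eqref{eq:hyp} suffices, so assume $\rho>1$. We discuss $B$; the block $B'$ is symmetric. A single is assigned the size $V=\rho$.

\textbf{Weights.} If $B$ is a close pair, $q_{a-1}$ lies in an arc of length $O(\Lambda/K)$. If it is a split pair, $q_{a-1}$ lies in one of $O(V^2/\rho)$ such arcs. By \eqref{eq:fold}, $q_{a+1}$ then lies in the same number of arcs of length $O(\Lambda^2/K)$, and each of them allows $O(\Lambda^2)$ symbols at time $a+1$. This time is high. So the weight is $\lesssim1/\rho$ for a close pair, and $\lesssim V^2/\rho^2$ for a split pair or a single.

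\textbf{The outer time of a pair.} Let $B=\{o,a\}$. Put $L_0=1$ for a close pair and $L_0=v_{a-1}$ for a split pair. Continue the branch backwards by the real recurrence. Then $K\,dq_{a-1}=(v_a-r_a^+)\,dx-dx'/L$, so $v_{a-1}$ varies by $O(\Lambda^2)$ on $Q$. The formula for $y_a$ defines a smooth function on all of $Q$ that satisfies \eqref{eq:y}, and $x_o=Kq_o$ satisfies
\begin{equation}\label{eq:xo}
dx_o=L_0\,(y_a\,dx-dx'/L).
\end{equation}
In particular $q_o$ meets $\lesssim1$ lifts of its low arc. We fix one of them.

\textbf{Singles and split pairs.} Call $\omega$ \emph{very steep} if $|\Delta\omega|\ge|\Delta x|/2$ whenever
\begin{equation}\label{eq:very}
|\Delta x|\ge\min(|\Delta x'|,\Lambda\rho^{-1/2}).
\end{equation}
By \eqref{eq:y}, $y_a$ is very steep. For a split pair, $y_o$ is very steep on each of the sets $\{\pm y_a\ge\Lambda/V\}$. To see this, join two points of such a set that satisfy \eqref{eq:very} by a segment. Along it $|dy_a/dx|=1+o(1)$, so the mean of $\pm y_a$ is at least $\Lambda/V+|\Delta x|/3$. By \eqref{eq:xo},
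\[
|\Delta x_o|\ge c\Lambda|\Delta x|+cV|\Delta x|^2-CV|\Delta x'|/\rho\ge\tfrac12c\Lambda|\Delta x|.
\]
Lemma~\ref{lem:lip} gives $\Delta y_o=\pm(1+o(1))\Delta x_o+O(|\Delta x|)$, which proves the assertion.

Put $\omega_B=y_o$ if $B$ is split and $|y_a|\ge\max(|y_o|,\Lambda/V)$, and $\omega_B=y_a$ otherwise. This function is very steep on each of three pieces. We claim that
\begin{equation}\label{eq:om}
|\omega_B|\lesssim\sigma_B\rho/V,\qquad|\omega_B|\lesssim\sqrt{\sigma_B}.
\end{equation}
For a single this is clear. For a split pair put $Y=\max(|y_o|,|y_a|)+1/V$. Either $|\omega_B|=\min(|y_o|,|y_a|)$ or $Y\lesssim1/V$. Since $|\det S_B|>1/(\rho V)$,
\[
|\omega_B|Y\lesssim|y_oy_a|+V^{-2}\le C\frac\rho V|\det S_B|\le C\frac\rho V\sigma_BY.
\]
This is the first bound, and it implies the second if $\sigma_B\le1/\rho$. Otherwise use $|\omega_B|\lesssim\sigma_B+1/V$, which holds because the eigenvalues of $S_B$ are within $C/V$ of its diagonal entries.

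\textbf{Close pairs.} Put $\hat y=v_o-1/v_{o-1}$, omitting the last term if $o-1$ is outside the window, and put $R=\hat yy_a-1$. The times $o-1$ and $a+1$ are high, so $|R-\det S_B|\lesssim\rho^{-2}$. On $Q$ we have $|\hat y|\le C\Lambda^2$, and $v_{o-1}$ varies by $O(\Lambda^4)$. By \eqref{eq:der} and \eqref{eq:xo}, the first two $x$-derivatives of $r_a^+$ and of $1/v_{o-1}$ are $O(\Lambda^6\rho^{-2})$. Up to errors of this order, for suitable signs $\iota,\iota'$,
\[
\partial_xy_a=\iota,\quad\partial_x^2y_a=0,\quad\partial_x\hat y=\iota'y_a,\quad\partial_x^2\hat y=\iota\iota'.
\]
Hence $\partial_x^2R=\pm3y_a+O(1/\rho)$. Also $|\partial_{x'}R|\lesssim1/\rho$. The inequality $|R|\le1/2$ forces $|y_a|\ge c\Lambda^{-2}$, which for fixed $x'$ defines at most two intervals. The sublevel estimate on them gives $|\{x:|R|\le s\}|\lesssim\sqrt s$ for all $s>0$.

\textbf{Conclusion.} If neither block is a close pair, \eqref{eq:om} gives $|\omega_B\omega_{B'}|\lesssim t/(VV')$. By \eqref{eq:hyp} the probability is
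\[
\lesssim K^{-2}\,\frac{\min(V,V')^2}{\rho^2}\,\frac t{VV'}\le t\Err.
\]
Otherwise the weight is $\lesssim1/\rho$. For every type of block, the two previous steps show the following. If $s\ge\rho^{-2}$, each section of $\{\sigma_B\le s\}$ at fixed $x'$ has length $\lesssim\sqrt s$. If $s\ge1/\rho$, so does its projection to the $x$-axis. Cover the event by $O(\log K)$ sets $\{\sigma_B\le s,\ \sigma_{B'}\le s'\}$ with $s,s'\ge\rho^{-2}$ and $\rho^{-2}\le ss'\lesssim t\rho^{-2}$. One of $s,s'$ is at least $1/\rho$, so each set has area $\lesssim\sqrt{ss'}\lesssim t/\rho$. The probability is again $\lesssim t\Err$.
\end{proof}

Call a window \textbf{separated} if $\sigma_B\sigma_{B'}>\Lambda^{10}\rho^{-2}$ for all consecutive blocks. This fails with probability $\lesssim\Err$. In a separated window, the block-diagonal part $S_0$ of $S$ satisfies $\bigl\||S_0|^{-1/2}(S-S_0)|S_0|^{-1/2}\bigr\|=o(1)$. Therefore
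\begin{equation}\label{eq:dom}
\det S\sim\prod_B\det S_B,\qquad|(S^{-1})_{aa}|\le2/\sigma_B\quad(a\in B).
\end{equation}

\subsection{Growth at a bounded time}

\begin{prop}\label{prop:ldp}
There is $N_0=N_0(\eta)$ such that $\PP(|D_{1,N}|<M^{(1-\theta)N})\lesssim\Err$ for each fixed $N\ge N_0$.
\end{prop}

\begin{proof}
We may assume that $[1,N]$ is separated and that all $\sigma_B>K^{-3}$. Split this event into $O(\log^NK)$ sets $A$ by fixing the blocks, the sizes of the $\sigma_B$, the sizes $V_j$ at the times that are not low, and the component of $\{|v|\le\Lambda\}$ or $\{V_j\le|v|<2V_j\}$ containing each $q_j$. The map $(q_0,q_1)\mapsto(q_0,q_{N+1})$ has Jacobian $D_{1,N}$. By Khovanskii's theorem it has bounded multiplicity on $A$ once the symbols are given. Hence
\[
\PP(A)\le C\,\#\{\text{symbol sequences on }A\}\big/\inf_A|D_{1,N}|.
\]
Here $D_{1,N}$ is $\det S$ times the product of the determinants of the maximal links. For a pair, the norm of $S_B$ is at least $1/|L_0|$, so $|L_0\det S_B|\ge\sigma_B$. Let $p$ be the number of blocks. A low time has $O(1)$ symbols, so the count behind \eqref{eq:weight} and \eqref{eq:dom} give
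\begin{equation}\label{eq:count}
|D_{1,N}|\ge cK^{-4p}\prod V_j\ \text{ on }A,\qquad\PP(A)\le CK^{4p}\prod(1/V_j+V_j/K).
\end{equation}

We next bound $p$ by a better count. Let $a'<a<b$ be consecutive low times, and let the symbols up to time $a$ be given. They fix the branch of $(a',a)$, so $q_a$ and $q_{a+1}$ lie in intervals of length $O(\Lambda^2/K)$. If $q_{j-1}$ and $q_j$ lie in intervals of length $\ell$, there are $O(1+V_j\ell)$ symbols at time $j$, and each confines $q_{j+1}$ to an interval of length $O(\min(1,V_j\ell))$. So the link $(a,b)$ has $O(1+\Lambda^2|L|/K)$ symbol sequences. This is $O(\Lambda^2|L|/\rho)$ if the link is weak, and $O(\Lambda^2)$ otherwise. For the two outer links and the first inner one, use the bound $O(|L|)$. For $p\ge2$, separation gives $\prod\sigma_B\ge K^{-3}(\Lambda^5/\rho)^{p-1}$, and so
\[
\PP(A)\le CK\Lambda^{4p}\rho^{2-p}\cdot K^3(\rho/\Lambda^5)^{p-1}\le CK^6\Lambda^{-p}.
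\]

We may thus assume $p\le p_0=12/\eta$. By \eqref{eq:count} we may also assume that at most $p_1=(4p_0+6)/\min(\eta,\theta/2)$ of the $V_j$ are below $K^{1-\theta/2}$. Indeed, each set $A$ discarded in these two steps has area $O(K^{-6})$. On the remaining sets $|D_{1,N}|\ge cK^{-4p_0+(1-\theta/2)(N-2p_0-p_1)}$. This exceeds $M^{(1-\theta)N}$ when $N$ is large in terms of $\eta$.
\end{proof}

\section{The corrections of order four and higher}\label{sec:high}

For $n\ge5$ we bound the integrand of $J_n$ in absolute value. For $n=4$ we use a cancellation. In this section, the links of $[1,n]$ are those between consecutive elements of the set formed by $1$, $n$ and the low times.

\begin{lemma}\label{lem:weak}
For fixed $n\ge2$,
\[
\EE\bigl[\,|\log|1-X_n||\,;\ [1,n]\text{ has a weak link}\bigr]\lesssim\Err.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:crude} we may replace the integrand by $\min(1,|X_n|)$. Fix the low times and a weak link $(a,b)$. For $s\in\{1,2\}$ and $t\in\{n-1,n\}$, identity \eqref{eq:pluck} reads
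\[
D_{s,t}=L^{-1}D_{s,b-1}D_{a+1,t}\,(1-G_sG'_t/L^2),
\]
where $G_s=(H_{s,b-1}^{-1})_{aa}$ and $G_t'=(H_{a+1,t}^{-1})_{bb}$; these are zero if $s>a$, respectively $t<b$. The prefactors cancel in \eqref{eq:tele}. So it suffices to bound the mean of $\min(1,|G_sG'_t|\rho^{-2})$ for each $s,t$.

We may assume that $[s,b-1]$ and $[a+1,t]$ are separated. If $a$ is low, then $|G_s|\le2/\sigma_B$ for its block $B$, by \eqref{eq:dom}. Otherwise $a=1$ and $|G_s|\le2/|v_1|$. The same applies at $b$.

If both ends are low, their blocks are consecutive blocks of $[s,t]$, and we sum Proposition~\ref{prop:two} dyadically. If only one end is low and it belongs to a pair, we use Lemma~\ref{lem:one}(a) in the same way. In the remaining cases, cut the range of each end that is not low into arcs of length about $\Lambda/K$. On each arc $|v|\asymp V$ for some $V\ge\Lambda$, and the sum of $1/V$ over the arcs is $\lesssim1$. At a single low end, steepness shows that $\{|y|\le u\}$ has area $\lesssim u$. So the integral over a branch is $\lesssim\rho^{-2}$ times a factor $1/V$ for each end that is not low. Sum with \eqref{eq:area}.
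\end{proof}

\begin{prop}\label{prop:five}
We have $\EE|\log|1-X_n||\lesssim\Err$ for fixed $n\ge5$. If $\rho=1$, this holds for fixed $n\ge2$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:weak} we may assume that $\rho>1$ and that there is no weak link. Then no time of $[2,n-1]$ is high, and no two adjacent ones both have $|v_j|>\mu$. By Lemma~\ref{lem:nonres} all times of $[3,n-2]$ have $|v_j|>\mu$. Hence $n=5$, $|v_2|,|v_4|\le\mu<|v_3|$, and the times $1$ and $5$ are high.

Apply \eqref{eq:split} to the window $[1,4]$, with the threshold $\mu$. Since $D_{1,4}=v_1v_3(y_2y_4-v_3^{-2})$, the part of our event where $|D_{1,4}|\le t$ has probability $\lesssim t\Err$ for $t\ge1$. The same holds for $D_{2,5}$. Now use $\min(1,|X_5|)\le\min(1,D_{1,4}^{-2})+\min(1,D_{2,5}^{-2})$ and Lemma~\ref{lem:crude}.
\end{proof}

\begin{prop}\label{prop:four}
If $\rho>1$, then $|J_4|\lesssim\Err$.
\end{prop}

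\begin{proof}
Put $\psi(u)=\log|1-1/u|$, $\alpha=1/v_1$ and $U=(v_2v_3-1)(v_3v_4-1)$. Let $U^\alpha$ be the same expression with $v_2-\alpha$ in place of $v_2$. By \eqref{eq:tele},
\[
\log|1-X_4|=\psi(U^\alpha)-\psi(U).
\]
We remove $\alpha$ by a change of variables. For $\mu_1\in[0.75\mu,0.85\mu]$ and $\mu_2\in[0.15\rho,0.2\rho]$ put
\begin{align*}
\Omega_0&=\{|v_2|,|v_3|\le\mu_1\},&\Omega_0^*&=\{|v_2|,|v_3|\le\mu\},\\
\Omega_1&=\{|v_2|\le\mu_1<|v_3|\le\mu_2\},&\Omega_1^*&=\{|v_2|\le\mu,\ \mu/2<|v_3|<\rho/4\}.
\end{align*}
Outside $\Omega_0$, $\Omega_1$ and the time reflection of $\Omega_1$ there is a weak link, and $X_4$ is symmetric under this reflection. It therefore suffices to bound the modulus of the integral over $\Omega=\Omega_0$ and $\Omega=\Omega_1$, on average over $\mu_1,\mu_2$. In each case we find $\kappa\in\{\rho^{-3/2},\rho^{-1/2}\}$ and $\Theta\colon\Omega\to\Omega^*$ with these properties.
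\begin{enumerate}
\item[(i)] $\Theta$ is injective with Jacobian $1+O(\kappa)$. On the symmetric difference $\Omega\triangle\Theta\Omega$, one of $|v_2|,|v_3|$ is within $C/\rho$ of $\mu_1$ or $\mu_2$.
\item[(ii)] $|U^\alpha-U\circ\Theta|\le C\kappa(1+|U\circ\Theta|)$.
\item[(iii)] With $Z=\min(|U|,|U-1|)$, we have $\PP(\Omega^*\cap\{Z\le t\})\lesssim t\Err/\kappa$ for $t\ge\kappa$.
\end{enumerate}
These properties suffice. By (ii), $|\psi(U^\alpha)-\psi(U\circ\Theta)|\le C\kappa/(Z\circ\Theta)$ wherever $Z\circ\Theta$ exceeds a large multiple of $\kappa$. By (iii) and Lemma~\ref{lem:crude}, this difference has integral $\lesssim\Err$ over $\Omega$, and also $\int_{\Omega^*}|\psi(U)|\,dm\lesssim\Err/\kappa$. By (i), $\int_\Omega\psi(U\circ\Theta)\,dm$ then differs from $\int_{\Theta\Omega}\psi(U)\,dm$ by $\lesssim\Err$. Finally, a given point lies in $\Omega\triangle\Theta\Omega$ for a fraction $O(\rho^{-3/2})=O(\kappa)$ of the pairs $(\mu_1,\mu_2)$.

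\textbf{The region $\Omega_0$.} Take $\kappa=\rho^{-3/2}$. The times $1$ and $4$ are high on $\Omega_0^*$. Let $\Theta$ fix $q_3$ and replace $v_2$ by $v_2-\alpha$. At fixed $q_3$ we have $dq_1/dq_2=v_2$, so $|d\alpha/dv_2|\le C\kappa$. The density $1/|v'(q_2)|$ changes by a factor $1+O(K^{-2})$. This gives (i).

The map changes $v_4$ by $O(1/\rho)$, so the left side of (ii) is at most $C|v_3|\,|(v_2-\alpha)v_3-1|/\rho$. This is $O(\rho^{-2})$ if $|v_3|\le8/\rho$, and $O(\rho^{-2}|U\circ\Theta|)$ otherwise.

For (iii), fix $q_2$ and put $\alpha'=1/v_4$. Both $d\alpha'/dv_3$ and $v_2\alpha'$ are $o(1)$, and
\[
U=v_4(v_2v_3-1)(v_3-\alpha'),\qquad U-1=v_4v_3\bigl(v_2(v_3-\alpha')-1\bigr).
\]
Let $|U|\le t$. If $|v_2v_3-1|\ge1/2$, then $|v_3-\alpha'|\le Ct/\rho$. Otherwise $|v_3-1/v_2|\le Ct/\rho$. The same argument applies to $U-1$, with $v_3$ and $v_3-\alpha'$ exchanged. Integrating over $|v_2|\le\mu$ gives the bound $CK^{-2}t\mu/\rho$, which is (iii).

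\textbf{The region $\Omega_1$.} Take $\kappa=\rho^{-1/2}$. Time $1$ is high on $\Omega_1^*$. Put $\xi=v_2-1/v_3$ and $\xi'=v_4-1/v_3$, so that $U=v_3^2\xi\xi'$. Along the curves $q_4=\mathrm{const}$,
\[
\frac{dq_3}{dq_2}=\frac1{v_3},\qquad\frac{dq_1}{dq_2}=\xi,\qquad\Bigl|\frac{d\xi}{dq_2}\Bigr|=K\bigl(1+O(1/\rho)\bigr).
\]
Let $\Theta$ move along these curves and replace $\xi$ by $\xi-\alpha$. We have $|d\alpha/d\xi|\le C\rho^{-3/2}$, and $\Theta$ changes $v_3$ by $O(1/(\rho|v_3|))$. In the coordinates $(\xi,q_4)$ the density of $m$ is $(1+O(1/\rho))/(4\pi^2K|v_3|)$. This gives (i). The factor $v_3^2\xi'=v_3^2v_4-v_3$ changes by $O((|\xi'|+1/|v_3|)/\rho)$, and $|\xi|\le C|v_3|$. This gives (ii).

For (iii), use the branches of the link $(2,4)$ with threshold $\mu/2$, over rectangles $Q$ with sides comparable to $\mu$. Let $v_3$ have size $V$; it is constant on the branch up to a factor $1+O(\kappa)$. If $Q$ meets $\{|v_4|\le K/2\}$, then $\xi$ and $\xi'$ are steep, and $Z\le t$ confines $\xi\xi'$ to two intervals of length $O(t/V^2)$. Otherwise $\xi'$ is also constant up to a factor $1+O(\kappa)$, and $\xi$ is confined to two intervals of length $O(t/(V^2K))$. In both cases the area is $\lesssim tV^{-2}\mu/(\mu+\min_Q|v_4|)$. Multiply by the weight $O(V/\rho)$ and by $K^{-2}$, and sum over $Q$ and $V\ge\mu/4$. The result is $\lesssim tK^{-2}\rho^{-3/2}$, which is (iii).
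\end{proof}

\section{The corrections of order two and three}\label{sec:low}

Both computations rest on Jensen's formula in the form
\begin{equation}\label{eq:jensen}
\frac1{2\pi}\int_0^{2\pi}\log|K\cos t-u|\,dt=\log\frac K2+\Gamma\Bigl(\frac uK\Bigr)\qquad(u\in\mathbb R),
\end{equation}
where $\Gamma(u)=\operatorname{arccosh}|u|$ for $|u|>1$ and $\Gamma(u)=0$ otherwise. The first integral is the one evaluated in \cite{TL}.

\begin{lemma}\label{lem:J2}
$J_2=K^{-2}+O(K^{-4})$.
\end{lemma}

\begin{proof}
By \eqref{eq:jensen}, $J_2=\EE\,\Gamma((1/v_1-2)/K)$. On $[-1,1]$ the density of $v_1$ is $(1+O(K^{-2}))/(\pi K)$. Substituting $v_1=1/(2\pm Ku)$ and adding the two signs gives
\[
J_2=\frac{2+O(K^{-2})}{\pi K^2}\int_1^\infty\frac{\operatorname{arccosh}u}{u^2}\,du.
\]
The integral equals $\pi/2$.
\end{proof}

\begin{prop}\label{prop:J3}
If $\rho>1$, then $\bigl|J_3-\zeta(3/2,\{k\})/(2\pi^{3/2}K^{7/2})\bigr|\lesssim\Err$.
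\end{prop}

\begin{proof}
Given $q_2=q$, write $q_1=s+t$ and $q_3=s-t$, where $s=\phi(q)/2$ and $t$ is uniform. With $y=v_2$, $b=2-1/y$ and $u=K\cos t$,
\[
1-X_3=\frac{P(u)}{(v_1-1/y)(v_3-1/y)},\qquad P(u)=u^2+2bu\cos s+4b-4-K^2\sin^2s.
\]
Let $\Psi(y,s)$ be the mean of $\log|1-X_3|$ over $t$, regarded as a function of independent variables $y$ and $s$.

Let $|y|>10/\rho$, so that $|b|\le K/5$. The discriminant of $P$ is $4y^{-2}+4(K^2-b^2)\sin^2s>0$. By \eqref{eq:jensen}, $\Psi$ is the sum of $\Gamma(u/K)$ over the two real roots $u$. Now
\[
P(\pm K)=w_\pm(w_\pm-2/y),\qquad w_+=v(s),\quad w_-=v(s+\pi).
\]
So a root lies beyond $\pm K$ exactly when $0<yw_\pm<2$. When $y=v(q)$ and $s=\phi(q)/2$, the triples $(s,q,s)$ and $(s+\pi,q,s+\pi)$ are pieces of orbits, to which Lemma~\ref{lem:nonres} applies.

\textbf{The arcs $|v_2|\le10/\rho$.} We show that they contribute $\lesssim\Err$; by symmetry consider the arc about $q_*$. Freeze $s$ at $s_*=\phi(q_*)/2$, that is, replace $v_3$ by $\bar v_3=v(\phi(q_*)-q_1)$. By \eqref{eq:fold}, $|v_3-\bar v_3|\le C\rho^{-2}$. By Lemma~\ref{lem:nonres}, $\max(|v_1|,|\bar v_3|)\ge\rho/4$. The means over $q_1$ of the logarithms of the denominators do not change. Put $\alpha=1/v_1$ and $\alpha'=1/\bar v_3$. The determinant $D_{1,3}=v_3(yv_1-1)-v_1$ becomes $\bar D=v_1\bar v_3(y-\alpha-\alpha')$, and
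\[
|D_{1,3}/\bar D-1|\le\frac{C\rho^{-3}\max(|\alpha|,|\alpha'|)}{|y-\alpha-\alpha'|}.
\]
The minimum of the right side and $1$ has integral $\lesssim K^{-2}\rho^{-3}$. The conclusion of Lemma~\ref{lem:crude} is immediate for $\bar D$. So freezing costs $\lesssim\Err$.

The frozen integrand is
\[
\log\Bigl|\frac{y(y-\alpha-\alpha')}{(y-\alpha)(y-\alpha')}\Bigr|=\log\Bigl|1-\frac{\alpha\alpha'}{(y-\alpha)(y-\alpha')}\Bigr|.
\]
Its integral over $y\in\mathbb R$ is zero, since all zeros and poles are real. By scaling, its absolute integral is $O(|\alpha\alpha'|^{1/2})$, whose mean is $O((\rho K)^{-1/2})$. Hence $\int_{\mathbb R}\Psi(y,s_*)\,dy=0$. At $s_*$ we have $|w_\pm|\ge\rho/4$, so $\Psi(y,s_*)=0$ for $|y|>10/\rho$. On our arc the density of $y$ is constant up to $O(K^{-3})$. The frozen contribution is therefore $O(K^{-3}(\rho K)^{-1/2})=O(\Err)$.

\textbf{The resonant intervals.} Let $|y|>10/\rho$ and $0<yw<2$, where $w$ is $w_+$ or $w_-$. Then $|w|<\rho/4$, so $|y|>\mu$ by Lemma~\ref{lem:nonres}. Hence $w=o(1)$ and $\cos s=O(1/K)$. The outer root exceeds $K$ in modulus by $(1+O(K^{-2}))\,w(2/y-w)/(2K)$. Up to factors $1+O(K^{-2})$, we thus have
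\[
\Psi=K^{-1}\sqrt{w(2/y-w)},\qquad|dw/dq|=K|y|/2.
\]
So these $q$ form intervals, one adjacent to each zero of $w_+$ or $w_-$, that is, to each solution of $\phi(q)\equiv\pm2q_*\pmod{2\pi}$. On each interval $y$ is constant up to a factor $1+O(\mu^{-3})$. The area of a half-disc then gives the contribution $(1+O(\mu^{-3}))/(2K^2|y|^3)$ to $J_3$.

It remains to sum $|y|^{-3}$ over these solutions. Those with $|y|>K/2$ number $O(K)$ and contribute $O(K^{-2})$. For the others we use \eqref{eq:fold} and $\phi(q_*)\pm2q_*\equiv K+O(1/K)$. For each $j\ge0$ up to a multiple of $K$ there are eight solutions, from two signs, two critical points and two sides. They satisfy
\[
y^2=4\pi K(j+\{k\})\bigl(1+O(1/\rho+(j+1)/K)\bigr).
\]
Since $K\{k\}\ge\rho/2\pi$, the sum is $8(4\pi K)^{-3/2}\zeta(3/2,\{k\})+O(\rho^{-2})$, and it is $O(\rho^{-3/2})$. Dividing by $2K^2$ proves the proposition.
\end{proof}

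\section{The proof of the main results}\label{sec:end}

We now combine the recursion with the estimates at bounded times.

\begin{thm}\label{thm:main}
For every $\varepsilon>0$ there is $k_\varepsilon$ such that for all $k\ge k_\varepsilon$ with $d>0$,
\[
\Bigl|h_m(f_k)-\log\frac K2-\frac1{K^2}-\frac{\zeta(3/2,\{k\})}{2\pi^{3/2}K^{7/2}}\Bigr|\le\frac{K^\varepsilon}{K^4d^2}.
\]
Moreover $|h_m(f_k)-\log(K/2)|\le K^{-2+\varepsilon}$ for all $k\ge k_\varepsilon$.
\end{thm}

\begin{proof}
Fix $N\ge N_0(\eta)$ and put $n=30N$. Since $|D_{0,2N-1}|\le\|T_{0,2N}\|$, Propositions~\ref{prop:rec} and~\ref{prop:ldp} show that, outside a set of area $\lesssim\Err$,
\begin{equation}\label{eq:good}
g(1,1+l)\ge0.9\,l\quad(l\ge n),\qquad|D_{1,n}|\ge1.
\end{equation}
Where $\lambda_+>0$, let $s$ be the unit stable Oseledets vector at time $1$. The transfer matrices are conjugate to the derivatives of $f_k$ by a constant matrix. So Pesin's formula and the ergodic theorem give
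\[
h_m(f_k)=-\EE\bigl[\log\|T_{1,2}s\|\,;\ \lambda_+>0\bigr].
\]
Let $e$ be the unit vector along $(D_{2,n},D_{1,n})$, which is annihilated by the first row of $T_{1,n+1}$. Under \eqref{eq:good} we have $\lambda_+>0$, and both $e$ and $s$ make an angle $O(M^{-0.9n})$ with the most contracted direction of $T_{1,n+1}$. For $e$ this follows from $|D_{1,n}|\ge1$, and for $s$ from \eqref{eq:angle}. Elsewhere the integrands are bounded by $\log M$. Hence $|h_m(f_k)+\EE\log\|T_{1,2}e\||\lesssim\Err$.

The vector $T_{1,2}e$ is parallel to $(D_{3,n},D_{2,n})$, and
\[
-\log\|T_{1,2}e\|=\log\Bigl|\frac{D_{1,n}}{D_{2,n}}\Bigr|+\frac12\log\Bigl(1+\frac{D_{2,n}^2}{D_{1,n}^2}\Bigr)-\frac12\log\Bigl(1+\frac{D_{3,n}^2}{D_{2,n}^2}\Bigr).
\]
Under the mean we may replace $D_{3,n}/D_{2,n}$ by $D_{2,n-1}/D_{1,n-1}=(1-X_n)D_{2,n}/D_{1,n}$. The last two terms then differ by at most $|\log|1-X_n||$. By \eqref{eq:tele} and Proposition~\ref{prop:five},
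\[
\bigl|h_m(f_k)-\log(K/2)-J_2-J_3-J_4\bigr|\lesssim\Err.
\]

The exponent hidden in $\lesssim$ is absolute, so we may choose $\eta$ small in terms of $\varepsilon$. If $\rho>1$, then $\Err=K^{-4}d^{-2}$, and the expansion follows from Lemma~\ref{lem:J2} and Propositions~\ref{prop:four} and~\ref{prop:J3}. The second assertion follows as well, because the zeta term is $O(K^{-2}(Kd)^{-3/2})$. If $\rho=1$, Proposition~\ref{prop:five} gives $|h_m(f_k)-\log(K/2)|\lesssim K^{-2}$. In this case $Kd<\Lambda^{10}$, so both $K^{-2}$ and the zeta term are $\lesssim K^{-4}d^{-2}$, and the expansion holds again.
\end{proof}

\begin{corollary}\label{cor:main}
Let $\varepsilon>0$. As $k\to\infty$ with $d\ge K^{-1+\varepsilon}$,
\[
K^2\bigl(h_m(f_k)-\log(K/2)\bigr)\to1.
\]
In particular $h_m(f_k)>\log(K/2)$ for all large $k$ of this kind. For all large $k$,
\[
m\{\lambda_+<0.9\log K\}\le K^{-2+\varepsilon}(1+Kd)^{-2}.
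\]
\end{corollary}

\begin{proof}
For $d\ge K^{-1+\varepsilon}$, the zeta term and the error in Theorem~\ref{thm:main} are $O(K^{-2-\varepsilon})$. The last bound follows from \eqref{eq:good}, since $\Err\lesssim K^{-2}(1+Kd)^{-2}$.
\end{proof}

\end{document}
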